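\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{prg}[lma]{}
\newtheorem{dfn}[lma]{Definition}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\K}{\mathrm{K}}
\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}

\begin{document}
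\title{A classification of simple ASH-algebras of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the scaled Cuntz semigroup and the $\K_1$-group classify unital simple separable approximately subhomogeneous $C^*$-algebras of stable rank one. We assume neither $\mathcal Z$-stability, nor strict comparison, nor any bound on dimension growth. The classification covers the Villadsen algebras of the first type, and it extends to the crossed products of all minimal homeomorphisms of infinite compact metric spaces. The main step is a classification, by the Cuntz semigroup, of *-homomorphisms from subhomogeneous algebras of any dimension into a class of real rank zero algebras in which perforation is allowed.
\end{abstract}
\maketitle

\section{Introduction}

Unital simple separable nuclear $\mathcal Z$-stable $C^*$-algebras satisfying the UCT are determined by $\K$-theory and traces. See \cite{CGSTW} and the references therein. Without $\mathcal Z$-stability this fails, even in stable rank one. Building on the work of Villadsen \cite{V98}, Toms \cite{T08} exhibited simple AH-algebras of stable rank one that agree on the Elliott invariant and differ on the Cuntz semigroup. Further examples appear in \cite{HP23}. This raises the question: does the Cuntz semigroup supply all of the missing information?

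The positive results are of two kinds. The first kind restricts the dimension of the building blocks. Following \cite{CE08} and \cite{RS10}, Robert \cite{R12} classified *-homomorphisms from inductive limits of one-dimensional NCCW-complexes with trivial $\K_1$-group into any $C^*$-algebra of stable rank one. Cantier \cite{C23} studied the domain $\CC(\T)$. He proved that $\Cu$ distinguishes unitary elements when the codomain has stable rank one, real rank zero and trivial $\K_1$-group, and that the de la Harpe--Skandalis determinant is an obstruction in general. Planar spectra are considered in \cite{AEL}. The second kind allows large dimensions within specific families. Elliott, Li and Niu \cite{ELN} classified certain Villadsen algebras with a fixed seed space by the $\K_0$-group and the radius of comparison, and this was extended in \cite{EN25}. General simple A(S)H-algebras with diagonal maps and general simple transformation group algebras are named in \cite{ELN} as the next targets.

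We answer the question for all unital simple ASH-algebras of stable rank one.

\begin{thm*}
Let $A,B$ be unital simple separable locally subhomogeneous $C^*$-algebras of stable rank one. Let $\theta\colon\Cu(A)\to\Cu(B)$ be an isomorphism with $\theta[1_A]=[1_B]$, and let $\theta_1\colon\K_1(A)\to\K_1(B)$ be an isomorphism. Then there is a *-isomorphism $A\to B$ inducing $\theta$ and $\theta_1$.
\end{thm*}

In particular, the scaled unitary Cuntz semigroup of \cite{C21} is a complete invariant for this class. The proof only needs subhomogeneous approximations up to errors of small Cuntz class (Theorem \ref{thm:main}), which gives a dynamical consequence.

\begin{cor*}
Crossed products of minimal homeomorphisms of infinite compact metric spaces, of any mean dimension, are classified by $(\Cu,[1],\K_1)$.
\end{cor*}

Both results rest on a classification of *-homomorphisms. Its codomains are those of \cite{C23} just mentioned, subject to a divisibility condition. Its domains include every $\CC(\T^d)$, so it classifies in particular all commuting tuples of unitary elements.

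\begin{thm*}
Let $C$ be unital, separable and locally subhomogeneous. Let $M$ be a unital $C^*$-algebra of real rank zero and stable rank one, with $\K_1(M)=0$ and with divisible Murray--von Neumann semigroup. Then $\Cu$ classifies unital *-homomorphisms from $C$ to $M$.
\end{thm*}

Here $M$ need not be simple or nuclear, and $\K_0(M)$ may have torsion and perforation. An error that is small in trace may then be large in the Cuntz order, so we cannot argue by tracial approximation. We solve the problem in a larger algebra and then bring the solution back.

Section \ref{sec:descent} contains the main new argument. If an inclusion $M\subseteq N$ is an isomorphism on Murray--von Neumann semigroups, then *-homomorphisms from $C$ and their unitary equivalences descend from $N$ to $M$. The proof is by induction on the dimension. Inside a $d$-cell we use a small solid torus, on which a *-homomorphism amounts to $d-1$ coordinates and one commuting unitary element. In Section \ref{sec:hom} we construct suitable algebras $N$ by free constructions. In Section \ref{sec:measure} we complete a simple algebra of stable rank one ``in measure'' and show that $\Cu$ determines the completion. In Section \ref{sec:class} we return to the algebras themselves, using the lifting method of Schafhauser \cite{S20,S24}, further developed in \cite{CGSTW}, and Szab\'o's uniqueness theorem \cite{Sz26}.

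\section{Preliminaries}

We fix a free ultrafilter $\omega$ on $\N$. We write $D_\omega$ for the norm ultrapower of $D$, $\M_l(D)$ for its matrix algebras and $V(D)$ for its Murray--von Neumann semigroup. We say that $V(D)$ is \emph{divisible} if $V(D)=mV(D)$ for all $m\geq1$.\\

\noindent$\bullet$ \textbf{Cuntz semigroups.} We refer to \cite{GP} for the basic theory. We say that $\Cu$ \emph{classifies} unital *-homomorphisms from $C$ to $M$ if it induces a bijection from their approximate unitary equivalence classes onto the $\Cu$-morphisms $\Cu(C)\to\Cu(M)$ that preserve the class of the unit.

Let $D$ be unital of stable rank one. Then $V(D)$ is cancellative and is the set of compact elements of $\Cu(D)$, and $\K_1(D)=\mathcal U(D)/\mathcal U_0(D)$. We have \emph{weak cancellation}: $x+z\ll y+z$ implies $x\ll y$. The algebra $D$ has real rank zero exactly when every element of $\Cu(D)$ is the supremum of an increasing sequence of compact elements \cite{CEI}. Finally, $\Cu$ classifies unital *-homomorphisms from $\CC([0,1])$ to $D$ \cite{CE08,R12}.

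We will use the following result of Fu \cite[Proposition 3.3]{F26}. It applies because $\Cu(B)$ has infima that distribute over addition \cite{APRT}.

\begin{prop}\label{prop:Fu}
Let $B$ be simple, separable and of stable rank one. Let $r'\ll r$ and $a\neq0$ in $\Cu(B)$, and let $m\geq1$. Then there are $c\ll s$ with $ms\leq r$, $s\leq c+a$ and $r'\leq ms+ma$.
\end{prop}

\noindent$\bullet$ \textbf{Real rank zero.} Let $\RR$ be the class of unital $C^*$-algebras with real rank zero, stable rank one and trivial $\K_1$-group. In real rank zero, any unitary element connected to the identity is a limit of unitary elements with finite spectrum \cite{L93}. If $a,b$ are positive contractions with $ab=a$, there is a projection $p$ with $ap=a$ and $pb=p$ \cite{Br91}. The $\K_1$-group of an ideal embeds in that of the algebra, because projections lift from quotients \cite{BP91}.

It follows that $\RR$ is closed under matrix algebras, corners and ultrapowers. For $M\in\RR$, every hereditary subalgebra of $M\otimes\KK$ has real rank zero and trivial $\K_1$-group, and $\K_0(M)$ has Riesz interpolation.\\

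\noindent$\bullet$ \textbf{Cell complexes.} A $C^*$-algebra is \emph{locally subhomogeneous} if each finite subset is approximately contained, to any precision, in a subhomogeneous subalgebra. Separable algebras of this kind are nuclear and satisfy the UCT \cite{D03}. The \emph{noncommutative cell complexes} form the smallest class that contains the finite-dimensional algebras and is closed under unital pullbacks
\[
C=C_0\oplus_{\CC(S^{k-1},\M_n)}\CC(D^k,\M_n),\qquad k\geq0 .
\]
By \cite{ENST}, each finite subset of a unital separable locally subhomogeneous algebra is approximately contained, to any precision, in a unital image of a noncommutative cell complex.

\section{Descent of *-homomorphisms}\label{sec:descent}

A unital inclusion $M\subseteq N$ of algebras in $\RR$ is \emph{tight} if $V(M)\to V(N)$ is bijective. This section is devoted to the following result.

\begin{thm}\label{thm:descent}
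Let $M\subseteq N$ be tight and let $C$ be unital, separable and locally subhomogeneous.

(i) Any unital *-homomorphism $C\to N_\omega$ is unitarily equivalent to one with values in $M_\omega$.

(ii) Two unital *-homomorphisms $C\to M_\omega$ that are unitarily equivalent in $N_\omega$ are unitarily equivalent in $M_\omega$.
\end{thm}

The inclusion $M_\omega\subseteq N_\omega$ is again tight, and in the rest of this section we denote it by $M\subseteq N$. It is \emph{saturated} in the following sense. Consider countably many *-polynomial equations with coefficients in $N$, in bounded unknowns that each range over $M$ or over $N$. If every finite subsystem has arbitrarily good approximate solutions, then the system has a solution. The same holds in corners of matrix algebras.

\subsection{Forms of Hilbert modules}
Let $H$ be a countably generated Hilbert $N$-module. A \emph{form} of $H$ is a closed $M$-submodule $R$ such that $\langle R,R\rangle\subseteq M$ and $RN$ spans a dense subspace of $H$. Then $H\simeq R\otimes_MN$, so that $\LL(R)\subseteq\LL(H)$, and $\KK(R)$ contains an approximate unit of $\KK(H)$. Hence
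\begin{equation}\label{eq:max}
\xi\in H\text{ and }\langle R,\xi\rangle\subseteq M\quad\Longrightarrow\quad\xi\in R .
\end{equation}
In particular, two forms of $H$ are equal as soon as one contains the other.

\begin{prg}[Localization and gluing]\label{prg:glue}
Let $Y$ be compact metrizable and let $\CC(Y)$ act unitally on $H$. For $U\subseteq Y$ open, put $H_U:=\overline{\CC_0(U)H}$. A \emph{form over $U$} is a $\CC(Y)$-invariant form $R$ of $H_U$. It restricts to a form $R_W:=\overline{\CC_0(W)R}$ over $U\cap W$, for any open $W$. If a form $R'$ of $H$ contains $R$, then \eqref{eq:max} gives $\CC_0(U)R'\subseteq R$.

Suppose that $R$ and $S$ are forms over $U$ and $W$ that agree over $U\cap W$. Then $\overline{R+S}$ is a form over $U\cup W$. Indeed, for $f\in\CC_0(U)$ and $g\in\CC_0(W)$ we can write $\bar fg=\bar h_1h_2$ with $h_i\in\CC_0(U\cap W)$. Thus $\langle f\xi,g\eta\rangle=\langle h_1\xi,h_2\eta\rangle\in M$ for $\xi\in R$ and $\eta\in S$.
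\end{prg}

\begin{dfn}
Let $C$ be unital and separable. A \emph{$C$-system} $(H,\varphi,e,R)$ consists of a unital *-homomorphism $\varphi\colon C\to\LL(H)$, a positive contraction $e\in\KK(H)$ that commutes with $\varphi(C)$, and a $\varphi$-invariant form $R$ over $\{e<1\}$. We say that $C$ has (P), respectively (U), if the following holds for every $C$-system and every $0<t<1$.
\begin{itemize}
\item[(P)] There is a $\varphi$-invariant form of $H$ that contains $R_{\{e<t\}}$.
\item[(U)] If $R_0,R_1$ are $\varphi$-invariant forms of $H$ that contain $R$, then $R_1=vR_0$ for a unitary $v\in\LL(H)$ that commutes with $\varphi(C)$ and is the identity on $H_{\{e<t\}}$.
\end{itemize}
\end{dfn}

Both properties pass to finite direct sums and from $C$ to $\M_n(C)$, since modules and invariant forms decompose accordingly.

\begin{prg}[Two conventions]
Replacing $e$ by $\min(e/t,1)$ and $R$ by $R_{\{e<t\}}$ gives a new $C$-system. We call this \emph{shrinking}. Since $t$ can be taken arbitrarily close to $1$, we may shrink finitely many times in a proof of (P) or (U). We do so without mention after each use of these properties. Forms obtained from (P) then contain $R$, and hence are invariant under $e$. Unitaries obtained from (U) are the identity over $\{e<1\}$, and hence commute with $e$.

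Next, let $\CC(Y)$ act on $H$ and commute with $\varphi(C)$. Let $K\subseteq Y$ be closed, and assume that some function equal to $1$ on $K$ acts compactly. Any $\varphi$-invariant form over $Y\setminus K$ then defines a $C$-system, by taking for $e$ such a function with values in $[0,1]$ and support close to $K$. So (P) and (U) apply to forms over $Y\setminus K$, and their conclusions hold outside any prescribed neighbourhood of $K$.
\end{prg}

\subsection{Dimensions zero and one}
The disc case of the next lemma is the hole-punching argument of Friis and R{\o}rdam \cite{FR96}.

\begin{lma}\label{lma:surgery}
Let $\pi$ be an action of $\CC(Y)$ on $H$. Let $O\subseteq Y$ be an open set such that $(\overline O,O)$ is a closed interval or a closed disc together with its interior, and such that $\pi(\CC_0(O))\subseteq\KK(H)$. In the disc case, assume that $\CC_0(O)\to\KK(H)$ is zero on $\K_0$. Then there is an action $\pi'$ that vanishes on $\CC_0(O)$ and satisfies
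\[
\pi'(f)-\pi(f)\in\KK(H_O),\qquad\|\pi'(f)-\pi(f)\|\leq2\diam f(\overline O).
\]
If $R$ is a form over an open set containing $\overline O$, we can arrange that $\pi'(f)-\pi(f)\in\KK(R_O)$, so that $R$ remains invariant.
\end{lma}

\begin{proof}
We treat the case where $R$ is given. Otherwise, replace $R_O$ by $H_O$. The coordinate of $\overline O$ acts on $R_O$ as an operator $z$. Modulo $\KK(R_O)$, it is a projection in the interval case and a unitary in the disc case.

In the first case there is a projection $w\in z+\KK(R_O)$, since $\KK(R_O)$ has real rank zero and trivial $\K_1$-group \cite{BP91}. In the second case, an approximate unit of projections yields a partial isometry in $z+\KK(R_O)$. The difference of its two defect projections is, up to sign, the image of the Bott class. So it vanishes in $\K_0(N)\simeq\K_0(M)$. The defect projections are equivalent by cancellation, and we obtain a unitary $w\in z+\KK(R_O)$.

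Put $\pi'(f):=\pi(f)+(f(w)-f(z))$, where $f(w)-f(z)\in\KK(R_O)\subseteq\KK(H)$. This map is multiplicative on $H_O$, and also modulo the ideal $\KK(H_O)$ of $\pi(\CC(Y))+\KK(H_O)$. Hence it is a *-homomorphism, and it has the stated properties.
\end{proof}

We refer to this operation as \emph{removing} $O$.

\begin{lma}\label{lma:point}
The algebra $\C$ has (P) and (U).
\end{lma}

\begin{proof}
Remove an interval $(t,t')$, with $t'<1$, from the spectrum of $e$. Let $q\in\KK(H)$ be the spectral projection of the new operator for $[t',1]$. Then $(1-q)R$ is a form of $(1-q)H$ that contains $R_{\{e<t\}}$. By \ref{prg:glue}, any form of $H$ that contains $R$ is the sum of $(1-q)R$ and a form of $qH$. The module $qH$ is finitely generated and projective. It has a form because $V(M)\to V(N)$ is onto. Any two of its forms differ by a unitary because this map is injective.
\end{proof}

\begin{lma}\label{lma:approx}
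To prove (P), it suffices to find, for all $t<1$, all finite $F\subseteq C$ and all $\epsilon>0$, a form $R'\supseteq R_{\{e<t\}}$ of $H$ such that $\varphi(F)$ is within $\epsilon$ of $\LL(R')$. To prove (U), it suffices to obtain $\|[v,\varphi(c)]\|<\epsilon$ for $c\in F$ in place of exact commutation.
\end{lma}

\begin{proof}
Let $t<t'<1$ and fix a form $R_*\supseteq R_{\{e<t'\}}$ of $H$. Let $k:=f(e)$, where $0\leq f\leq1$ is continuous, vanishes near $0$ and equals $1$ exactly on $[t,1]$. Then $k\in\KK(R_*)$, and there is a projection $p\in\KK(R_*)$ with $pk=k$. A unitary $w$ is the identity on $H_{\{e<t\}}$ if and only if $(w-1)(1-k)=0$. In that case $w-1\in p\KK(H)p$, and $w$ commutes with $k$ and with the operators $(1-k^2)\varphi(c)$, which lie in $\LL(R_*)$.

By Lemma \ref{lma:point}, the forms that the hypothesis provides for $t'$ can be written $w^*R_*$ with such a $w$. So the equations
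\[
wk\varphi(c)kw^*=x_c,\qquad x_c\in p\KK(R_*)p,\quad \|x_c\|\leq\|c\|,
\]
have approximate solutions. Now $p\KK(R_*)p\subseteq p\KK(H)p$ is a corner of some $\M_l(M)\subseteq\M_l(N)$. Saturation gives an exact solution for all $c$ in a countable dense set, and $w^*R_*$ is the required form.

For (U), take $R_*=R_0$ and fix one of the unitaries $v_0$ given by the hypothesis. The others are of the form $v_0w$, with $w$ as above and $w-1\in p\KK(R_0)p$. Apply saturation to the equations $[v_0w,k\varphi(c)k]=0$.
\end{proof}

\begin{lma}\label{lma:graph}
If $X$ is a finite graph, then $\CC(X)$ has (P).
\end{lma}

\begin{proof}
Fix $t,F,\epsilon$. Subdivide $X$ so that the functions in $F$ vary very little on each edge. The pair $(\varphi,e)$ is an action of $\CC(X\times[0,1])$. The ideal $\CC_0(X\times(0,1])$ acts compactly and has trivial $\K$-theory. Fix $s\in(t,1)$. By Lemma \ref{lma:surgery}, for each midpoint $x$ of an edge we may remove a small disc in $X\times(t,1)$ centred at $(x,s)$, while keeping $R$ invariant.

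At heights close to $s$, the support of the new action misses the midpoints. At these heights we push the first coordinate along the edges towards the vertices. This changes $\varphi(F)$ only slightly and keeps $R$ invariant. Over some interval $(s_1,s_2)\ni s$, the support now lies in the segments $\{y\}\times(s_1,s_2)$, where $y$ is a vertex. Remove these segments, again keeping $R$ invariant.

The spectral projection $q$ of the new $e$ for $[s_2,1]$ is compact and commutes with the new $\varphi$. Moreover, $(1-q)R$ is an invariant form of $(1-q)H$ that contains $R_{\{e<t\}}$. On $qH$ every operator is compact, so we may remove all the open edges. The resulting action is a direct sum of point evaluations on finitely generated projective modules, and each of these modules has a form. We conclude by Lemma \ref{lma:approx}.
\end{proof}

\subsection{The general case}
Let $C$ be obtained from $C_0$ by attaching finitely many cells $\CC(D^k,\M_n)$ with $k\geq1$. Let $\rho\in C$ be the central element equal to $1$ in $C_0$ and to $|x|$ on each cell. For $0<s<1$, let $g_s\colon C\to C$ be the *-homomorphism induced by $x\mapsto x/\max(|x|,s)$ on each cell. In a $C$-system we localize with respect to the commuting pair $(\varphi(\rho),e)$.

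\begin{lma}\label{lma:cell}
Assume that $C_0$ has (P) and (U). Let $(H,\varphi,e,R)$ be a $C$-system, let $0<s<s'\leq1$, and let $S\supseteq R$ be a $\varphi$-invariant form over $\{\rho<s'\}\cup\{e<1\}$. After shrinking, the following hold.

(i) There is a form of $H$ that contains $R$ and is invariant under $\varphi\circ g_s$.

(ii) If $R_0,R_1\supseteq S$ are $\varphi$-invariant forms of $H$, then $R_1=vR_0$ for a unitary $v$ that commutes with $\varphi\circ g_s$ and is the identity over $\{e<1\}$.
\end{lma}

\begin{proof}
Radial extension of the attaching map defines a unital action $\varphi_0$ of $C_0$ on $H^\circ:=H_{\{\rho>0\}}$. It preserves the restriction of any $\varphi$-invariant form. Fix $s<s''<s'$ and a function $\chi$ equal to $1$ on $[0,s]$ and supported in $[0,s'')$. If $c\in C$ has image $c_0\in C_0$, then
\begin{equation}\label{eq:gs}
\varphi(g_s(c))=\chi(\rho)\varphi(g_s(c))+(1-\chi(\rho))\varphi_0(c_0).
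\end{equation}
Functions of $(\rho,e)$ supported in $\{\rho>0,\ e>0\}$ act compactly on $H^\circ$. So (P) for $C_0$ gives a $\varphi_0$-invariant form of $H^\circ$ that contains the restriction of $S$ to $\{0<\rho<s''\}\cup\{\rho>0,\ e<1\}$. Glue it with $S_{\{\rho<s''\}}$, using the action of $\min(\rho/s'',1)$. Both terms in \eqref{eq:gs} preserve the resulting form, which proves (i).

For (ii), apply (U) for $C_0$ on $H^\circ$. The unitary obtained is the identity over $\{0<\rho<s''\}$, so it extends by the identity to $H$. It maps $R_0$ onto $R_1$ and commutes with both terms in \eqref{eq:gs}.
\end{proof}

\begin{prop}\label{prop:complex}
For any finite simplicial complex $X$, the algebra $\CC(X)$ has (P) and (U).
\end{prop}

\begin{proof}
We argue by induction on $d=\dim X$. The case $d=0$ follows from Lemma \ref{lma:point}. Let $d\geq1$, and fix a system, a finite set $F\subseteq\CC(X)$ and $\epsilon>0$. Subdivide $X$ so that $\diam f(\sigma)<\epsilon$ for every $f\in F$ and every simplex $\sigma$. We view the $d$-simplices as cells attached to the $(d-1)$-skeleton. Note that $\|g_s(f)-f\|<\epsilon$ for all $f\in F$ and \emph{all} $s$. For $d=1$, property (P) is Lemma \ref{lma:graph}. Steps 1 to 3 prove it for $d\geq2$.\\

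\emph{Step 1: We treat $d-1$ coordinates on a solid torus.}

In the interior of each $d$-simplex, embed a solid torus $D^{d-1}\times\T$ whose core $\{0\}\times\T$ passes through the centre of the cell. Write their union as $\Delta\times\T$, where $\Delta$ is a disjoint union of discs with coordinate $r$. Let $T$ be the interior of this union. The coordinate $r$ extends to a continuous map $X\to\Delta/\partial\Delta$ that is constant off $T$. Its target has dimension $d-1$. By induction, there is a form of $H$ that contains $R$ and is invariant under $\CC(\Delta/\partial\Delta)$.

Let $S_1$ be its restriction to $H_T$. This is a form of $H_T$ that is invariant under $\CC(\Delta)$ and $e$, and that agrees with $R$ over $\{e<1\}$. The remaining coordinate acts on $H_T$ as a unitary $u$, which commutes with $\CC(\Delta)$ and $e$ and preserves $R_T$.\\

\emph{Step 2: We correct $u$ by means of uniqueness in dimension $d-1$.}

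The forms $S_1$ and $uS_1$ agree over $\{e<1\}$. So we may glue the restriction of $S_1$ to $\{|r|>2/3\}\cup\{e<1\}$ with the restriction of $uS_1$ to $\{|r|<1/3\}\cup\{e<1\}$. Functions of $(|r|,e)$ supported in $\{|r|<1,\ e>0\}$ act compactly on $H_T$. By (P) for $\CC(\Delta)$, there is a $\CC(\Delta)$-invariant form $S_2$ of $H_T$ such that
\[
S_2=S_1\ \text{ over }\{|r|>3/4\}\cup\{e<1\},\qquad S_2=uS_1\ \text{ over }\{|r|<1/4\}.
\]
By (U) for $\CC(\Delta)$, we have $S_2=vS_1$ for a unitary $v\in\LL(H_T)$ that commutes with $\CC(\Delta)$ and is the identity over $\{|r|>4/5\}\cup\{e<1\}$.

Put $u':=v^*u$. This unitary commutes with $\CC(\Delta)$ and $e$, and it equals $u$ over $\{|r|>4/5\}\cup\{e<1\}$. Over $\{|r|<1/4\}$ we have $u'S_1=v^*S_2=S_1$.\\

\emph{Step 3: We prove (P).}

For $f\in\CC(X)$, the operator $f(r,u')-f(r,u)$ on $H_T$ vanishes over $\{|r|>4/5\}$. So it extends by zero to $H$, and we can define
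\[
\varphi'(f):=\varphi(f)+\bigl(f(r,u')-f(r,u)\bigr).
\]
This is a unital *-homomorphism, as one checks on $H_T$ and over the complement of the closed tori $\{|r|\leq4/5\}$. It commutes with $e$, agrees with $\varphi$ over $\{e<1\}$, and is within $2\epsilon$ of $\varphi$ on $F$.

By Step 2, gluing $R$ with the restriction of $S_1$ to $\{|r|<1/4\}$ gives a $\varphi'$-invariant form. The open tori $\{|r|<1/4\}$ contain $\{\rho<s'\}$ for some $s'>0$. For $s<s'$, Lemma \ref{lma:cell}(i) gives a form of $H$ that contains $R$ and is invariant under $\varphi'\circ g_s$. This map is within $3\epsilon$ of $\varphi$ on $F$, so (P) follows from Lemma \ref{lma:approx}.\\

\emph{Step 4: We deduce (U) from (P), for any $d\geq1$.}

Let $R_0,R_1\supseteq R$ be $\varphi$-invariant forms of $H$. Glue $R_1$ over $\{\rho<1/3\}\cup\{e<1\}$ with $R_0$ over $\{\rho>2/3\}\cup\{e<1\}$, and apply (P) for $\CC(X)$. We obtain a $\varphi$-invariant form $R_2\supseteq R$ of $H$ that agrees with $R_1$ over $\{\rho<1/4\}$ and with $R_0$ over $\{\rho>3/4\}$.

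For each open $d$-simplex $\sigma$, apply (U) for $\C$ to the forms $(R_0)_\sigma$ and $(R_2)_\sigma$ of $H_\sigma$. The unitaries obtained are the identity over $\{\rho>4/5\}\cup\{e<1\}$. So they combine into a unitary $v_1$ of $H$ with $v_1R_0=R_2$, and $\|[v_1,\varphi(f)]\|\leq2\epsilon$ for $f\in F$. Lemma \ref{lma:cell}(ii) gives a unitary $v_2$ with $v_2R_2=R_1$ that commutes with $\varphi\circ g_{1/5}$. Then $v_2v_1$ commutes with $\varphi(F)$ up to $4\epsilon$, and Lemma \ref{lma:approx} applies.
\end{proof}

\begin{prop}\label{prop:NC}
Every noncommutative cell complex has (P) and (U).
\end{prop}

\begin{proof}
It suffices to attach one cell $\CC(D^k,\M_n)$, with $k\geq1$, to an algebra $C_0$ that has both properties. Let $C$ be the result. Note that $g_s\to\id_C$ pointwise as $s\to1$.

Let $O$ be the interior of $D^k$. The map $f\mapsto\varphi(f\otimes e_{11})$ on $\CC_0(O)$ extends to a unital action of $\CC(S^k)$ on $H$. By Proposition \ref{prop:complex}, this action preserves a form $R'\supseteq R$ of $H$. Then $\C^n\otimes R'_O$ is a $\varphi$-invariant form over $\{\rho<1\}$ that agrees with $R$ over $\{e<1\}$. Glue it with $R$. Property (P) follows from Lemma \ref{lma:cell}(i), with $s$ close to $1$, and Lemma \ref{lma:approx}.

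For (U), let $s<s'<s''<1$. As in Step 4 above, (P) gives an invariant form $R_2\supseteq R$ that agrees with $R_1$ over $\{\rho<s'\}$ and with $R_0$ over $\{\rho>s''\}$. Property (U) for $\CC(D^k,\M_n)$, applied on $H_{\{\rho<1\}}$, gives a unitary that maps $R_0$ onto $R_2$ and commutes with $\varphi$. Lemma \ref{lma:cell}(ii) gives one that maps $R_2$ onto $R_1$ and commutes with $\varphi\circ g_s$. We conclude by Lemma \ref{lma:approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:descent}]
By local approximation and saturation, we may assume that $C$ is a noncommutative cell complex. Take $H=N$, $e=1$ and $R=0$. By tightness, the forms of $N$ are the modules $wM$ with $w\in\mathcal U(N)$. Such a form is $\varphi$-invariant exactly when $w^*\varphi(C)w\subseteq M$. Thus (P) gives (i).

Suppose that both $\varphi$ and $w^*\varphi w$ take values in $M$. By (U), there is a unitary $v$ that commutes with $\varphi(C)$ and satisfies $vM=wM$. Then $y:=v^*w\in\mathcal U(M)$ and $y^*\varphi y=w^*\varphi w$, which gives (ii).
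\end{proof}

\section{*-Homomorphisms into real rank zero algebras}\label{sec:hom}

We now build tight inclusions in which a given existence or uniqueness problem is solved by construction. We first need two lemmas that control the order on $\K_0$.

\subsection{Linear inequalities and free constructions}
Let $G$ be an ordered abelian group. Consider a finite system $\sum_jn_{ij}x_j\geq c_i$, with $n_{ij}\in\Z$ and $c_i\in G$. We call it \emph{consistent} if $\sum_i\lambda_ic_i\leq0$ whenever the $\lambda_i$ are nonnegative integers with $\sum_i\lambda_in_{ij}=0$ for all $j$. An equation counts as two inequalities. The following version of Farkas' lemma allows perforation. It is close in spirit to Wehrung's work on injectivity of ordered monoids.

\begin{lma}\label{lma:farkas}
Let $G$ be directed, with Riesz interpolation and with divisible positive cone. Then any consistent finite system has a solution in $G$.
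\end{lma}

\begin{proof}
The tuples $\lambda$ that cancel a given unknown $y$ form a finitely generated monoid, by Gordan's lemma. Its generators give a finite consistent system in the other unknowns. Any solution of the latter turns the original system into a consistent system in $y$. So it suffices to treat one unknown $x$. Let $E(m)$ be the statement that any consistent system in $x$ that contains an equation $mx=a$ is solvable.

Assume $E(k)$, and let a consistent system contain $kx\geq c$. Replace this inequality by $x\geq h$ and $kh=c$, with a new unknown $h$. Any combination of the new conditions that cancels $h$ is a nonnegative multiple of $kx\geq c$, so the system remains consistent. Eliminating $x$ and applying $E(k)$, we find $h\in G$ for which the system in $x$ is consistent. Thus $kx\geq c$ can be strengthened to some $x\geq h$ without losing consistency. The same holds with $-x$ in place of $x$.

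We prove $E(m)$ by induction. Modulo the equation, every other inequality reads $kx\geq c$ with $0\leq k<m$. Those with $k=0$ hold by consistency, which settles $m=1$. By the previous paragraph, we may assume that the others read $x\geq l_i$. If there are none, we use that $G$ is divisible. Otherwise, consistency gives $l_{i_1}+\dots+l_{i_m}\leq a$ for all indices. Interpolating in one summand at a time, we find $z_1,\dots,z_m$, each above all the $l_i$, with $z_1+\dots+z_m\leq a$. Choose $l$ with $l_i\leq l\leq z_j$ for all $i,j$. Then $a-ml=my$ for some $y\geq0$, and $x=l+y$ is a solution.

Finally, any consistent system in $x$ can now be strengthened to a consistent system $l_i\leq x\leq u_j$. This is solvable by interpolation and directedness.
\end{proof}

The next lemma is a $C^*$-algebraic counterpart of Bergman's results on universal ring constructions \cite{B74}. Its proof combines the classical linearization trick with a Hahn--Banach separation.

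\begin{lma}\label{lma:free}
Let $C,D$ be unital and let $\varphi,\psi\colon C\to D$ be injective *-homomorphisms, not necessarily unital. Let $D'$ be the universal $C^*$-algebra generated by a unital image of $D$ and an element $w$ with
\[
w^*w=\varphi(1),\qquad ww^*=\psi(1),\qquad w\varphi(c)=\psi(c)w\quad(c\in C).
\]
Let $p,q\in\M_l(D)$ be projections with $p\precsim q$ over $D'$. Then there are $m_1,m_2\geq0$ and orthogonal positive elements $a,b\in\M_{m_1+m_2}(C)$ such that
\begin{equation}\label{eq:free}
[p]+m_1[\varphi(1)]+m_2[\psi(1)]\leq[q]+[\varphi(a)]+[\psi(b)]\quad\text{in }\Cu(D).
\end{equation}
\end{lma}

\begin{proof}
Choose a matrix $x=qxp$, whose entries are sums of words in $D$, $w$ and $w^*$, such that $x^*x\geq p/2$. Suppose that these words contain in total $m_1$ occurrences of $w^*$ and $m_2$ occurrences of $w$. Put $m:=m_1+m_2$ and number the occurrences, going from right to left in each word.

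When $x$ is applied to a vector $\zeta=p\zeta$, the $j$-th occurrence receives an input $\alpha_j$, which we cut down by its source projection, and it returns an output $\beta_j$. Each $\alpha_j$ is a $D$-linear expression in $\zeta$ and the earlier outputs. Likewise, $x\zeta$ is a $D$-linear expression $Tz$ in $z:=(\zeta,\beta_1,\dots,\beta_m)$.

Now treat $z$ as a free variable in the range of $s:=\diag(p,f_1,\dots,f_m)$, where $f_j$ is the range projection of the $j$-th occurrence. Put $(\xi_jz,\eta_jz):=(\alpha_j,\beta_j)$ for an occurrence of $w$, and $(\xi_jz,\eta_jz):=(\beta_j,\alpha_j)$ for an occurrence of $w^*$. This defines matrices $\xi=\xi s$, $\eta=\eta s$ and $T=qTs$ over $D$. We claim that no state of $s\M_{l+m}(D)s$ vanishes on the real vector space
\[
\{\,\lambda T^*T+\eta^*\psi(\Lambda)\eta-\xi^*\varphi(\Lambda)\xi\ :\ \lambda\in\mathbb R,\ \Lambda\in\M_m(C)_{sa}\,\}.
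\]
Such a state would be given by a unit vector $z\in s\HH^{l+m}$, for some representation of $D$ on $\HH$. We would have $Tz=0$, and
\[
\langle\xi_iz,\varphi(c)\xi_jz\rangle=\langle\eta_iz,\psi(c)\eta_jz\rangle\quad\text{for all }i,j\text{ and }c\in C .
\]
So $\varphi(c)\xi_jz\mapsto\psi(c)\eta_jz$ defines a unitary equivalence between subrepresentations of $\varphi$ and $\psi$. Add to $\HH$ a sufficiently large multiple of the universal representation of $D$. As $\varphi$ and $\psi$ are injective, the complements of these subrepresentations in $\varphi(1)\HH$ and $\psi(1)\HH$ both become equivalent to the same large multiple of the universal representation of $C$. So the representation extends to $D'$, with $w\xi_jz=\eta_jz$ for all $j$. The $\beta_j$ are then the true outputs, and $x\zeta=Tz=0$. Hence $\zeta=0$ and, recursively, all $\beta_j=0$. This contradiction proves the claim.

By Hahn--Banach, the above space contains a positive invertible element of $s\M_{l+m}(D)s$. For the corresponding $\Lambda$, the element $T^*T+\eta^*\psi(\Lambda_+)\eta+\xi^*\varphi(\Lambda_-)\xi$ is invertible as well. This gives \eqref{eq:free} with $a:=\Lambda_-$ and $b:=\Lambda_+$.
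\end{proof}

We call the passage from $D$ to $D'$ \emph{adjoining an intertwiner}. We also use it for maps into $\M_k(D)$, in which case we adjoin the entries of $w$ to $D$.

\subsection{Construction of tight inclusions}
Fix a nonzero $M\in\RR$ with $V(M)$ divisible, and put $G:=\K_0(M_\omega)$. This is the bounded part of the ultrapower of $\K_0(M)$, and Lemma \ref{lma:farkas} applies to it. Call a separable unital subalgebra $M_0\subseteq M_\omega$ \emph{good} if $M_0\in\RR$ and $V(M_0)\to V(M_\omega)$ is injective. By the usual closing-off argument, any countable subset of $M_\omega$ lies in a good subalgebra.

We consider pairs $(D,\delta)$, where $D$ is unital and separable and $\delta\colon\K_0(D)\to G$ is a positive homomorphism. A unital *-homomorphism from $D$ to a separable $D'$ is \emph{conservative} if $\delta[p]\leq\delta[q]$ for all projections $p,q$ over $D$ such that $p\precsim q$ over $D'$.

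\begin{lma}\label{lma:cons}
(i) If $D\to D'$ is conservative, then $\delta$ extends to a positive homomorphism $\K_0(D')\to G$.

(ii) Adjoining an intertwiner between $\varphi$ and $\psi$ is conservative in each of the following cases.
\begin{itemize}
\item[(a)] $C$ has real rank zero and $\delta\circ\K_0(\varphi)=\delta\circ\K_0(\psi)$.
\item[(b)] $\delta$ is induced by a $\Cu$-morphism $\beta\colon\Cu(D)\to\Cu(M_\omega)$ with $\beta\circ\Cu(\varphi)=\beta\circ\Cu(\psi)$.
\end{itemize}
\end{lma}

\begin{proof}
(i) Additivity, positivity and agreement with $\delta$ form a countable system of linear inequalities, with one unknown for each element of $\K_0(D')$. A combination that cancels all the unknowns asserts that $\delta(x)\geq0$ for some $x\in\K_0(D)$ with positive image in $\K_0(D')$. This holds by conservativity. So every finite subsystem is solvable, by Lemma \ref{lma:farkas}. The system bounds each unknown by a multiple of $\delta[1]$. By countable saturation of ultrapowers, the whole system is solvable.

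(ii) In case (b), apply $\beta$ to \eqref{eq:free}, use $[a]+[b]\leq(m_1+m_2)[1_C]$, and cancel projections. In case (a), the left side of \eqref{eq:free} is compact. So we may replace $a$ and $b$ by projections in the hereditary subalgebras that they generate, and argue in the same way with $\delta$.
\end{proof}

\begin{prop}\label{prop:tight}
Let $(D,\delta)$ be a pair, let $M_0$ be good, and let $M_0\to D$ be a unital *-homomorphism under which $\delta$ restricts to the canonical map $\K_0(M_0)\to G$. Then there are a unital *-homomorphism $D\to N$, a good subalgebra $M_1\supseteq M_0$, and a tight inclusion $M_1\subseteq N$ that extends $M_0\to D\to N$.
\end{prop}

\begin{proof}
The map $M_0\to D$ is injective, since its kernel contains no nonzero projection. We describe three operations that preserve the hypotheses. After each one we extend $\delta$ by Lemma \ref{lma:cons}(i).

(1) \emph{We enlarge $M_0$ to any given good $M_0'\supseteq M_0$.} Equip $D\oplus M_0'$ with the sum of $\delta$ and the canonical map. Adjoin an intertwiner between the two copies of $M_0$, which is conservative by case (a). The corner of $1_D$ then contains a unital copy of $M_0'$ that extends $M_0$. Replace $D$ by this corner.

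(2) \emph{We make projections $p,q$ over $D$ equivalent when $\delta[p]=\delta[q]$.} If both are nonzero, apply case (a) with $C=\C$. If, say, $q=0$, pass to the quotient by the ideal generated by $p$. This is conservative, because $p'\precsim q'$ in the quotient implies $[p']\leq[q']+n[p]$ for some $n$.

(3) \emph{We make a unitary $u\in\M_k(D)$ a limit of unitaries with finite spectrum.} Replacing $D$ by $\M_k(D)$, assume that $k=1$. Let $X\subseteq\T$ be the spectrum of $u$ and let $Z\to X$ be a continuous surjection from the Cantor set. In $D\oplus\CC(Z)$, adjoin an intertwiner between the two copies of $\CC(X)$, and pass to the corner of $1_D$. Suppose that $p,q$ are projections over $D$ with $p\precsim q$ over this corner. The two components of \eqref{eq:free} read
\[
[p]+m_1[1_D]\leq[q]+[\varphi(a)],\qquad m_2[1_Z]\leq[\psi(b)].
\]
So $b$ has rank at least $m_2$ at each point of $X$, and $a$ has rank at most $m_1$. As $\dim X\leq1$, it follows that $[a]\leq m_1[1_X]$. Hence $\delta[p]\leq\delta[q]$, and this operation is conservative.

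Perform a sequence of these operations, with limit $(N,\delta)$, and let $M_1$ be the closed union of the good subalgebras. By the usual bookkeeping, we may treat every projection class, every pair of classes with the same value of $\delta$, and a dense set of unitaries, over every stage. By (3), unitaries with finite spectrum are dense in each $\mathcal U(\M_k(N))$. So $N$ has real rank zero and $\K_1(N)=0$. By (2), $\delta$ is injective on $V(N)$. So $N$ has cancellation, and hence stable rank one. By (1), $V(M_1)$ and $V(N)$ have the same image in $G$. Therefore $M_1\subseteq N$ is tight.
\end{proof}

\subsection{Uniqueness and Existence}

\begin{thm}\label{thm:hom}
Let $C$ be unital, separable and locally subhomogeneous. Let $M\in\RR$ with $V(M)$ divisible. Then $\Cu$ classifies unital *-homomorphisms from $C$ to $M$.
\end{thm}

\begin{proof}
\emph{Uniqueness.} Suppose that $\Cu(\varphi)=\Cu(\psi)$. The two maps have the same kernel, so we may assume that they are injective. Choose a good $M_0$ that contains their images, and adjoin to it an intertwiner between $\varphi$ and $\psi$. This is conservative by Lemma \ref{lma:cons}(ii)(b). Proposition \ref{prop:tight} gives a tight inclusion $M_1\subseteq N$ such that $\varphi$ and $\psi$ are unitarily equivalent in $N$. By Theorem \ref{thm:descent}(ii), they are approximately unitarily equivalent in $M_1\subseteq M_\omega$, and hence in $M$.

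\emph{Existence.} Let $\alpha\colon\Cu(C)\to\Cu(M)$ preserve the class of the unit. Passing to a quotient of $C$, we may assume that $\alpha$ vanishes only at $0$. Choose a sequence $(h_j)_j$, with $h_1=1_C$, that contains a dense set of positive contractions of each $\M_l(C)$. By the classification of maps from $\CC([0,1])$, there are positive contractions $k_j$ over $M$, of the same matrix size as $h_j$, such that the corresponding maps from $\CC([0,1])$ satisfy $\Cu(\varphi_{k_j})=\alpha\circ\Cu(\varphi_{h_j})$. Then $h_j$ and $k_j$ have the same spectrum $X_j$.

Choose a good $M_0$ that contains the entries of all the $k_j$. On $\Cu(C\oplus M_0)$, let $\beta$ be the sum of $\alpha$ and the canonical map to $\Cu(M_\omega)$. For each $j$, adjoin to $C\oplus M_0$ an intertwiner $w_j$ between the two copies of $\CC(X_j)$. Adjoining $w_1,\dots,w_n$ amounts to adjoining one intertwiner between two block diagonal copies of $\bigoplus_{j\leq n}\CC(X_j)$. This is conservative by Lemma \ref{lma:cons}(ii)(b), and so is the limit over $n$.

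Extend $\delta$, pass to the corner of $1_{M_0}$, and apply Proposition \ref{prop:tight}. We obtain a tight inclusion $M_1\subseteq N$ and a unital *-homomorphism $\Ad w_1\colon C\to N$ that sends each $h_j$ to a unitary conjugate of $k_j$. By Theorem \ref{thm:descent}(i), it is unitarily equivalent to some $\chi\colon C\to(M_1)_\omega$. By part (ii), applied to $\CC([0,1])$, each $\chi(h_j)$ is unitarily equivalent to $k_j$ over $(M_1)_\omega$.

Taking suitable coordinates, we get an asymptotically multiplicative sequence of unital completely positive maps $\gamma_n\colon C\to M$ such that $\gamma_n(h_j)$ approaches the unitary orbit of $k_j$, for each $j$. Any subsequence defines a *-homomorphism $C\to M_\omega$ that induces $\alpha$. By uniqueness for $M_\omega$, the maps $\gamma_n$ and $\gamma_{n'}$ are unitarily equivalent on any given finite set, to any given precision, for all large $n,n'$. So suitable unitary conjugates of a subsequence converge pointwise to a *-homomorphism, and it induces $\alpha$.
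\end{proof}

\section{Completion in measure}\label{sec:measure}

In the next two sections, $A$ and $B$ are unital, simple, separable, infinite-dimensional and of stable rank one. For nonzero $x,y\in\Cu(B)$ and $n\geq1$, there is $z\neq0$ with $nz\ll x,y$. By separability, there is a decreasing sequence $(a_n)_n$ of nonzero classes that is eventually below any given nonzero class.

\begin{prg}[Convergence in measure]\label{prg:measure}
For $\epsilon>0$ and $0\neq a\in\Cu(B)$, let $O(\epsilon,a)$ be the set of $x$ with $[(|x|-\epsilon)_+]\leq a$. These sets are stable under adjoints and under multiplication by contractions, and
\[
O(\epsilon,a)+O(\epsilon',a')\subseteq O(\epsilon+\epsilon',a+a').
\]
They define a metrizable uniform structure on $B$, and on each $\M_l(B)$, which we call \emph{convergence in measure}. The algebraic operations and the continuous functional calculus are uniformly continuous on bounded sets.

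Let $B^\flat$ be the quotient of $\ell^\infty(B)$ by the sequences that tend to $0$ in measure along $\omega$. (Compare the Cuntz-null sequences of \cite{FLL}.) The same formula defines convergence in measure on $B^\flat\supseteq B$. A Cuntz inequality in $B^\flat$ holds for $\omega$-almost all coordinates, after an arbitrarily small cut-down on the left and the addition of any nonzero class on the right. So the two notions of convergence agree on $B$.

Let $E_B\subseteq\ell^\infty(B)/c_0(B)$ be the $C^*$-algebra of bounded sequences that are Cauchy in measure, and let $J_B$ be the ideal of those that tend to $0$. Each such sequence converges in measure to its own class in $B^\flat$. We obtain an extension
\[
0\longrightarrow J_B\longrightarrow E_B\overset{q}{\longrightarrow}\widehat B\longrightarrow0,\qquad B\subseteq\widehat B\subseteq B^\flat,
\]
in which the unit ball of $\widehat B$ is the completion in measure of the unit ball of $B$. We will use the following transfer principle.
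\begin{itemize}
\item[(T)] If $(y_n)_n$ represents a solution in $B^\flat$ of finitely many equations with coefficients in $\widehat B$, then the errors made by $y_n\in B$ in these equations tend to $0$ in measure along $\omega$.
\end{itemize}
Indeed, the coefficients are limits in measure of their own representing sequences.
\end{prg}

\begin{lma}\label{lma:flat}
We have $B^\flat\in\RR$, and $V(B^\flat)$ is divisible.
\end{lma}

\begin{proof}
Stable rank one passes to $\ell^\infty(B)$ and to its quotients. Let $b=(b_n)_n\in\M_l(B^\flat)_+$, let $\epsilon>0$ and let $m\geq1$. Apply Proposition \ref{prop:Fu} to $[(b_n-2\epsilon)_+]\ll[(b_n-\epsilon)_+]$ and $a_n$. We obtain $c\ll s=[y]$. Choose $\eta>0$ with $c\leq[(y-2\eta)_+]$. Put $e_n:=f(y)$, where $f$ is $0$ on $[0,\eta]$, $1$ on $[2\eta,\infty)$ and linear in between. We may place $e_n$ in $\M_l(B)$. We have
\[
[e_n-e_n^2]+c\leq[(y-\eta)_+]\ll s\leq c+a_n ,
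\]
so $[e_n-e_n^2]\leq a_n$ by weak cancellation. Moreover,
\[
m[e_n]\leq[(b_n-\epsilon)_+],\qquad[(b_n-2\epsilon)_+]\leq m[(e_n-\tfrac12)_+]+2ma_n .
\]
So $e:=(e_n)_n$ is a projection over $B^\flat$ with $[(b-2\epsilon)_+]\leq m[e]\leq[b]$. Taking $m=1$ gives real rank zero. Taking $b$ to be a projection gives divisibility.

Let $u=(u_n)_n\in\mathcal U(B^\flat)$, with $u_n\in\mathcal U(B)$. Every class in $\K_1(B)$ is represented by a unitary in $1+\overline{xBx}$, for any nonzero $x\geq0$. So we may assume that $u_n\in\mathcal U_0(B)$, without changing $u$. By \cite{L93}, the constant $u_n$ is a norm limit in $B^\flat$ of exponentials $e^{ih}$ with $h=h^*$ and $\|h\|\leq\pi$. Taking coordinates, we find self-adjoint $h_n\in B$ with $\|h_n\|\leq\pi$ and $u_n-e^{ih_n}\in O(1/n,a_n)$. Thus $u$ is an exponential, and $\K_1(B^\flat)=0$.
\end{proof}

\begin{lma}\label{lma:hat}
The group $\K_0(\widehat B)$ is divisible and embeds in $\K_0(B^\flat)$. Moreover, $\K_1(\widehat B)=0$.
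\end{lma}

\begin{proof}
We work in matrices over $\widehat B$. Here ``small'' means as close to $0$ in measure as we wish.\\

\emph{Step 1: The algebra $\widehat B$ has real rank zero.}

Let $f$ rise from $0$ to $1$ on $[2/3,3/4]$, and let $g$ rise from $0$ to $1$ on $[1/4,1/3]$, both being constant elsewhere. Let $c$ be a positive contraction and put $k:=(g-f)(c)^{1/2}$. There is a projection $p$ over $B^\flat$ with $pf(c)=f(c)$ and $pg(c)=p$. Then $p=f(c)+kpk$. By (T), we find a positive contraction $c'=f(c)+kp_nk$ over $\widehat B$ such that $f(c)\leq c'\leq g(c)$ and $c'-c'^2$ is small. Note that $c'-c$ is small whenever $c-c^2$ is.

Iterating $c\mapsto c'$, we obtain a sequence that converges in measure to a projection. This projection lies in the hereditary subalgebra generated by $c$, and it acts as a unit on $(c-3/4)_+$. Real rank zero follows. We also see that $c$ is close in measure to a projection whenever $c-c^2$ is small.

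Real rank zero has the following consequence. If $y=pyp$ is small, with $p$ a projection, then there is a small projection $p'\leq p$ such that $\|y-p'yp'\|$ is as small as we wish. Indeed, take $p'$ in the hereditary subalgebra generated by $(|y|-\epsilon)_++(|y^*|-\epsilon)_+$.\\

\emph{Step 2: The map $V(\widehat B)\to V(B^\flat)$ is an order embedding.}

Let $p\precsim r$ over $B^\flat$. By (T), there is a contraction $x=rxp$ with $p-x^*x$ small. By Step 1 and polar decomposition, there is a partial isometry $v_1=rv_1p$ such that $p_1:=p-v_1^*v_1$ is small. By cancellation, $p_1\precsim r-v_1v_1^*$ over $B^\flat$. Repeat the argument. The series $\sum_jv_j$ converges in measure and implements $p\precsim r$. In particular $\widehat B$ has cancellation, and $\K_0(\widehat B)$ embeds in $\K_0(B^\flat)$.\\

\emph{Step 3: The monoid $V(\widehat B)$ is divisible.}

Let $p$ be a projection and let $m\geq1$. By Lemma \ref{lma:flat}, (T) and Step 1, there are a projection $e'$ and a contraction $x=px(e'\otimes1_m)$ such that $y:=e'\otimes1_m-x^*x$ and $p-xx^*$ are small. Apply Step 1 to the sum of the diagonal entries of $y$. We get $e\leq e'$ such that $e'-e$ is small and $\|(e\otimes1_m)y(e\otimes1_m)\|<1/2$. The polar decomposition of $x(e\otimes1_m)$ gives a unital copy of $\M_m$ in the corner of $p-p_1$, for a small projection $p_1\leq p$. Repeat with $p_1$ and sum the matrix units in measure. We obtain a unital copy of $\M_m$ in the corner of $p$.\\

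\emph{Step 4: We have $\K_1(\widehat B)=0$.}

Let $u_0$ be a unitary in the corner of a projection $p_0$. Over $B^\flat$, it is a product of two exponentials of self-adjoint elements of norm at most $\pi$ in that corner. By (T) and Step 1, $u_0$ is connected, by a path of length at most $8$ in its corner, to $u_1+(p_0-p_1)$. Here $p_1\leq p_0$ is small and $u_1$ is a unitary in the corner of $p_1$. Iterating, we obtain $(u_j,p_j)$ such that each $u_j\oplus u_{j+1}^*$ is connected to $p_j\oplus p_{j+1}$ by a path of uniformly bounded length.

If the $p_j$ decrease fast enough, Step 2 lets us place them orthogonally in one matrix algebra, and bounded diagonal sums converge in measure. Consider $u_0\oplus u_1^*\oplus u_2\oplus u_3^*\oplus\cdots$. Pairing the terms from the first one shows that it is null-homotopic. Pairing them from the second one shows that its class is $[u_0]$. So $[u_0]=0$.
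\end{proof}

\begin{dfn}
We say that $A$ is \emph{subhomogeneous in measure} if each finite subset of its unit ball can be approximated in measure, to any precision, by contractions from a unital subhomogeneous subalgebra.
\end{dfn}

Let $\theta\colon\Cu(A)\to\Cu(B)$ be an isomorphism with $\theta[1_A]=[1_B]$. A unital *-homomorphism $j\colon A\to B^\flat$ is a \emph{$\theta$-map} if $\Cu(j)$ is $\theta$ followed by $\Cu(B)\to\Cu(B^\flat)$. Equivalently,
\begin{equation}\label{eq:theta}
[(j(h)-t)_+]\leq\theta[(h-s)_+]+c,\qquad\theta[(h-t)_+]\leq[(j(h)-s)_+]+c
\end{equation}
for all $h\in\M_l(A)_+$, all $0<s<t$ and all $0\neq c\in\Cu(B)$. To remove $c$, read the inequalities in coordinates and let $c$ decrease slowly along $\omega$. Countably many instances of \eqref{eq:theta} suffice, and the whole family of inequalities passes to limits in measure of the pair $(h,j(h))$. A $\theta$-map sends $O(\epsilon,a)$ into $O(\epsilon,\theta(a))$.

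\begin{prop}\label{prop:completions}
If $A$ and $B$ are subhomogeneous in measure, then there is a *-isomorphism $\widehat A\to\widehat B$ that restricts to a $\theta$-map on $A$ and is a homeomorphism in measure on bounded sets.
\end{prop}

\begin{proof}
Let $C\subseteq A$ be unital and subhomogeneous. By Lemma \ref{lma:flat} and Theorem \ref{thm:hom}, the composite $\Cu(C)\to\Cu(A)\to\Cu(B^\flat)$ lifts to a unital *-homomorphism $j_C$, uniquely up to approximate unitary equivalence. Each $j_C$ sends $C\cap O(\epsilon,a)$ into $O(\epsilon,\theta(a))$. This has two consequences.

First, any two $\theta$-maps are approximately unitarily equivalent in measure, since they are so in norm on each $C$.

Second, choose subalgebras $C_n$ such that each $a\in A$ is the limit in measure of elements $c_n(a)\in C_n$ with $\|c_n(a)\|\leq\|a\|$. The maps $j_{C_n}\circ c_n$ are asymptotically *-linear and multiplicative in measure, and they satisfy each instance of \eqref{eq:theta} eventually. Taking suitable coordinates, we get maps $\gamma_n$ into $B$ with the same properties, defined on a countable dense $\mathbb Q[i]$-*-subalgebra of $A$.

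Every subsequence of $(\gamma_n)_n$ defines a $\theta$-map. By the first consequence, $\gamma_n$ and $\gamma_{n'}$ are unitarily equivalent on any given finite set, to any given precision in measure, for all large $n,n'$. So suitable unitary conjugates of a subsequence are pointwise Cauchy in measure. Their limit is a $\theta$-map $A\to\widehat B$, and it extends by uniform continuity to $\Phi\colon\widehat A\to\widehat B$. In the same way, $\theta^{-1}$ gives $\Psi\colon\widehat B\to\widehat A$.

By \eqref{eq:theta}, the restriction of $\Psi\Phi$ to $A$ is an $\id$-map. By the first consequence and (T), $\Psi\Phi$ is a pointwise limit in measure of inner automorphisms. The same holds for $\Phi\Psi$. The unit balls of $\widehat A$ and $\widehat B$ are separable and complete for metrics that are invariant under inner automorphisms, and the unitary conjugates of $\Phi$ and $\Psi$ are uniformly equicontinuous. So Elliott's approximate intertwining \cite[Section 2.3]{Ro02} applies to these metrics. It gives mutually inverse *-homomorphisms that are pointwise limits in measure of unitary conjugates of $\Phi$ and $\Psi$. These have the required properties.
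\end{proof}

\section{Simple algebras of stable rank one}\label{sec:class}

From now on, $A$ and $B$ are also nuclear and satisfy the UCT. We lift the isomorphism of Proposition \ref{prop:completions} along $q\colon E_B\to\widehat B$. Working with $E_B$, rather than with all bounded sequences, takes care of the determinants.

\subsection{Lifting}
For nonseparable $D$, we define $KK(A,D)$ as the limit over the separable subalgebras of $D$. The six-term sequences and the UCT remain valid \cite{S20,CGSTW}.

Let $0\to J_0\to E_0\to A\to0$ be a separable extension with $J_0$ stable. Assume that its forced unitization is \emph{purely large}. That is, for any positive $x$ in it that lies outside $J_0$, the algebra $\overline{xJ_0x}$ contains a stable subalgebra that is full in $J_0$. We use three known results.
\begin{itemize}
\item[(K1)] The extension is absorbing. In particular, it splits if its class in $KK^1(A,J_0)$ vanishes, and any splitting defines an absorbing representation $A\to\mathcal M(J_0)$. See \cite{EK01}, \cite{G16} and \cite[Section 5]{CGSTW}.
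\item[(K2)] Given a splitting $\varphi$, any element of $KK(A,J_0)$ is the class $[\varphi',\varphi]$ of a Cuntz pair, for some splitting $\varphi'$. See \cite[Section 5]{CGSTW}.
\item[(K3)] If $[\varphi',\varphi]=0$, then $\varphi'$ and $\varphi$ are approximately unitarily equivalent by unitaries in $1+J_0$. See \cite[Theorem A]{Sz26}.
\end{itemize}

Call a unital *-homomorphism $j\colon A\to\widehat B$ \emph{large} if, for each nonzero $a\in A_+$, there is a nonzero $c\in B_+$ with $c\precsim j(a)$ in $B^\flat$. A \emph{lift} of $j$ is a *-homomorphism $\varphi\colon A\to\M_2(E_B)$ with $q\varphi=j\oplus0$. We write $\iota\colon B\to E_B$ for the inclusion of the constant sequences.

\begin{lma}\label{lma:lift}
Let $j$ be large.

(i) Any $x\in KK(A,E_B)$ with $q_*x=[j]$ is the class of a lift.

(ii) For any lift $\varphi$ and any $\lambda\in KK(A,J_B)$, there is a lift $\varphi'$ with $[\varphi',\varphi]=\lambda$.

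(iii) Lifts with $[\varphi',\varphi]=0$ are approximately unitarily equivalent by unitaries in $1+\M_2(J_B)$.
\end{lma}

\begin{proof}
Let $x=(x_n)_n\in\M_2(E_B)_+$ be such that $q(x)$ is a nonzero element of $j(A)\oplus\C1$. By largeness, there are $\epsilon>0$ and $0\neq c\in\Cu(B)$ such that, for each $a\neq0$, we have $c\leq[(x_n-\epsilon)_+]+a$ for all large $n$. Choose $a\neq0$ with $2a\ll c$. Weak cancellation gives $a\leq[(x_n-\epsilon)_+]$ for all large $n$.

Let $y=(y_n)_n\in\M_2(J_B)_+$ and $\eta>0$. Then $(y_n-\eta)_+\precsim(x_n-\epsilon)_+$ for all large $n$. It follows that $y$ is a norm limit of elements $r^*xr$ with $r\in\M_2(J_B)$.

By a closing-off argument, any separable subset of $\M_2(E_B)$ lies in a separable unital subalgebra whose image contains $j(A)\oplus\C1$ and in which this property holds, with $y$ and $r$ in its intersection $J_0$ with $\M_2(J_B)$. For $x$ as above in this subalgebra, $\overline{xJ_0x}$ is then full in $J_0$. It is also stable. This follows from the Hjelmborg--R{\o}rdam criterion \cite{HR98}, by applying the property to $(1-e)x(1-e)$ for positive contractions $e\in\overline{xJ_0x}$. Taking $x=1$ shows that $J_0$ is stable. So (K1), (K2) and (K3) apply to the pullbacks along $j\oplus0$ of arbitrarily large separable subextensions. This gives (ii) and (iii).

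In (i), the boundary of $[j]$ in $KK^1(A,J_B)$ vanishes by exactness. So a lift $\varphi$ exists by (K1). The class $x-[\varphi]$ comes from $KK(A,J_B)$, and we correct $\varphi$ by (ii).
\end{proof}

\begin{lma}\label{lma:constant}
Let $j$ be large. Let $\kappa\in KK(A,B)$ satisfy $\kappa_0[1_A]=[1_B]$, and let $\varphi=(\varphi_n)_n$ be a lift with $[\varphi]=\iota_*\kappa$. Then there is a unital *-homomorphism $\varphi^\sharp\colon A\to B$ such that $\varphi^\sharp\oplus0$ is the pointwise norm limit of unitary conjugates of a subsequence of $(\varphi_n)_n$. Moreover, $\K_*(\varphi^\sharp)=\kappa_*$ and $\varphi^\sharp=\Ad u\circ j$ for a unitary $u\in\widehat B$.
\end{lma}

\begin{proof}
Let $r\colon\N\to\N$ satisfy $r(n)\geq n$, and let $r^*$ be the endomorphism $(x_n)_n\mapsto(x_{r(n)})_n$ of $E_B$. We have $qr^*=q$ and $r^*\iota=\iota$. So the quasi-homomorphism $(r^*,\id)$ induces a map $KK(A,E_B)\to KK(A,J_B)$ that vanishes on the image of $\iota_*$. Hence $[r^*\varphi,\varphi]=0$, and Lemma \ref{lma:lift}(iii) applies.

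It follows that, given a finite set $F\subseteq A$, $\epsilon>0$ and a neighbourhood $O$ of $0$ in measure, for all large $n\leq n'$ there is a unitary $v\in\M_2(B)$ with
\[
v-1\in O,\qquad\|v\varphi_{n'}(a)v^*-\varphi_n(a)\|<\epsilon\quad(a\in F).
\]
Indeed, a sequence of pairs $(n,n')$ for which this fails would define an $r$ that contradicts the above.

Choose $n_1<n_2<\cdots$ and such unitaries $v_k$ for the pairs $(n_k,n_{k+1})$, with summable errors and rapidly decreasing neighbourhoods. Then $\Ad(v_1\cdots v_k)\circ\varphi_{n_{k+1}}$ converges pointwise in norm to a *-homomorphism $A\to\M_2(B)$, and $v_1\cdots v_k$ converges in measure to a unitary. So the limit is unitarily equivalent to $j\oplus0$ over $\widehat B$, and to a reparametrization of $\varphi$ over $E_B$. It induces $\kappa_*$, because $\K_*(\iota)$ is injective. By cancellation, we may conjugate it so that it sends $1$ to $1\oplus0$.
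\end{proof}

Call a unital *-homomorphism $\varphi\colon A\to B$ an \emph{equivalence} if $\Cu(\varphi)$ and $\K_*(\varphi)$ are isomorphisms and the continuous extension $\widehat\varphi\colon\widehat A\to\widehat B$ is a *-isomorphism and a homeomorphism in measure on bounded sets. The next argument is modelled on \cite{S24}.

\begin{prop}\label{prop:rigid}
Any equivalence is approximately unitarily equivalent to a *-isomorphism.
\end{prop}

\begin{proof}
An equivalence $\varphi$ induces a map of extensions $\varphi_E\colon E_A\to E_B$, which is the isomorphism $\widehat\varphi$ on the quotients. By the UCT, $[\varphi]$ has an inverse $\kappa\in KK(B,A)$. The map $j:=\widehat\varphi^{-1}|_B$ is large. Applying $\widehat\varphi_*$ shows that $[j]=q_*\iota_*\kappa$. By Lemma \ref{lma:lift}(i), $j$ has a lift $\psi_0$ of class $\iota_*\kappa$.

Both $\varphi_E\psi_0$ and $\iota\oplus0$ are lifts of the inclusion $B\subseteq\widehat B$, and they have the same class in $KK(B,E_B)$. So $[\varphi_E\psi_0,\iota\oplus0]=\partial\beta$ for some $\beta\in KK^1(B,\widehat B)$. By Lemma \ref{lma:lift}(ii), there is a lift $\psi_1$ of $j$ with $[\psi_1,\psi_0]=-\partial(\widehat\varphi_*^{-1}\beta)$. By exactness and naturality,
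\[
[\psi_1]=\iota_*\kappa,\qquad[\varphi_E\psi_1,\iota\oplus0]=0 .
\]
Put $\psi:=\psi_1^\sharp\colon B\to A$. By Lemma \ref{lma:lift}(iii), $\varphi\psi\oplus0$ is approximately unitarily equivalent to $\id_B\oplus0$. Cutting down the unitaries, we see that $\varphi\psi$ is approximately inner.

It follows that $\Cu(\psi)$ is an isomorphism. By Lemma \ref{lma:constant}, $\psi$ is therefore an equivalence. The same argument gives $\varphi'\colon A\to B$ with $\psi\varphi'$ approximately inner. Both $\varphi$ and $\varphi'$ are approximately unitarily equivalent to $\varphi\psi\varphi'$. So $\psi\varphi$ is approximately inner as well, and we conclude by Elliott's intertwining \cite[Corollary 2.3.4]{Ro02}.
\end{proof}

\subsection{The classification}

\begin{thm}\label{thm:main}
Let $A,B$ be unital simple separable infinite-dimensional nuclear $C^*$-algebras of stable rank one that satisfy the UCT and are subhomogeneous in measure. Let $\theta\colon\Cu(A)\to\Cu(B)$ be an isomorphism with $\theta[1_A]=[1_B]$, and let $\theta_1\colon\K_1(A)\to\K_1(B)$ be an isomorphism. Then there is a *-isomorphism $A\to B$ inducing $\theta$ and $\theta_1$.
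\end{thm}

\begin{proof}
On compact elements, $\theta$ induces an isomorphism $\theta_0$ of the $\K_0$-groups. By the UCT, choose $\kappa\in KK(A,B)$ inducing $(\theta_0,\theta_1)$. Let $j\colon A\to\widehat B$ be the $\theta$-map of Proposition \ref{prop:completions}. It is large. By Lemma \ref{lma:hat} and the UCT,
\[
KK(A,\widehat B)\simeq\operatorname{Hom}(\K_0(A),\K_0(\widehat B))\subseteq\operatorname{Hom}(\K_0(A),\K_0(B^\flat)).
\]
Hence $[j]=q_*\iota_*\kappa$. Lemmas \ref{lma:lift} and \ref{lma:constant} give a unital $\varphi\colon A\to B$ with $\K_*(\varphi)=(\theta_0,\theta_1)$ and $\varphi=\Ad u\circ j$.

Let us check that $\Cu(\varphi)=\theta$. The two maps agree on classes of projections, by cancellation. Since $\varphi$ is a $\theta$-map, it satisfies \eqref{eq:theta} in $\Cu(B)$. Let $h\in\M_l(A)_+$ be such that $0$ is a limit point of its spectrum. Given $0<s<t$, choose $g\geq0$ supported in $(0,s)$ with $g(h)\neq0$. Take $c=\theta[g(h)]$ in the first inequality of \eqref{eq:theta} and $c=[\varphi(g(h))]$ in the second. We get $[(\varphi(h)-t)_+]\leq\theta[h]$ and $\theta[(h-t)_+]\leq[\varphi(h)]$. Letting $t\to0$ gives $[\varphi(h)]=\theta[h]$.

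Thus $\varphi$ is an equivalence, and Proposition \ref{prop:rigid} completes the proof.
\end{proof}

Matrix algebras are recognized by their scaled Cuntz semigroup, so the first theorem of the introduction follows. It applies to every unital simple AH-algebra of stable rank one. This includes the simple Villadsen algebras of the first type, with any seed space, and the examples of \cite{T08} and \cite{HP23}.

\begin{cor}
Let $h$ be a minimal homeomorphism of an infinite compact metric space $X$. Then $A:=\CC(X)\rtimes_h\Z$ satisfies the hypotheses of Theorem \ref{thm:main}. In particular, these crossed products are classified by $(\Cu,[1],\K_1)$.
\end{cor}

\begin{proof}
The algebra $A$ is simple and nuclear and satisfies the UCT. It has stable rank one by \cite{AL22}. Let $u$ be the canonical unitary and let $y\in X$. The subalgebra $A_y$ generated by $\CC(X)$ and $u\,\CC_0(X\setminus\{y\})$ is an ASH-algebra, and any nonzero positive element of $A$ dominates a nonzero positive element of $\CC(X)$ in the Cuntz order. See \cite[Section 7]{P14}.

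By minimality, any nonempty open set contains a translate of a neighbourhood of $y$. So positive contractions $f_n\in\CC(X)$ with $f_n(y)=1$ and with supports shrinking to $y$ tend to $0$ in measure. Hence $u$ is the limit in measure of $u(1-f_n)\in A_y$. The bounded sequences in $A_y$ that converge in measure in $A$ form a $C^*$-algebra. Its image under the limit map contains $\CC(X)$ and $u$, so it is $A$. Lifting contractions, we see that the unit ball of $A_y$ is dense in measure in that of $A$.
\end{proof}

\begin{cor}
Any $C^*$-algebra as in Theorem \ref{thm:main} is isomorphic to its opposite algebra, and every automorphism of its invariant $(\Cu,[1],\K_1)$ is induced by a *-automorphism.
\end{cor}

\begin{proof}
The hypotheses and the invariant do not change on passing to the opposite algebra. The second assertion is the case $A=B$ of Theorem \ref{thm:main}.
\end{proof}

\section{Closing Remark}
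We have not classified all simple nuclear $C^*$-algebras of stable rank one. The subhomogeneous structure enters only through Theorem \ref{thm:descent}. The free constructions of Section \ref{sec:hom} apply to any separable domain, and the lifting of Section \ref{sec:class} only needs nuclearity and the UCT. A descent theorem for nuclear domains would therefore settle the following.\\

\emph{\underline{Conjecture}:} The invariant $(\Cu,[1],\K_1)$ classifies unital simple separable nuclear $C^*$-algebras of stable rank one that satisfy the UCT.

\end{document}
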